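\documentclass[a4paper]{article}
\usepackage{geometry,amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\dist}{\mathrm{dist}}

\title{Classical and small-time quantum controllability\\ on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compare the controllability of a mechanical system on a closed Riemannian manifold, steered by finitely many potentials, with that of its Schr\"odinger equation. Neither the spectrum nor any symmetry of the manifold is assumed to be known, and we therefore work in the semiclassical regime.

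For analytic data we prove that classical controllability implies quantum controllability, with exactly two exceptions. If the classical system is controllable, then every unitary operator can be approximated by quantum propagators in arbitrarily small time if and only if the system is neither a Riemannian covering nor a Riemannian product. As consequences, a uniform electric field controls in small time a particle on any closed analytic hypersurface of $\R^n$, and two orthogonal fields control in small time a rotating molecule if and only if its dipole is orthogonal to no principal axis of inertia.
\end{abstract}

\textbf{Keywords:} Schr\"odinger equation, small-time controllability, bilinear control systems, correspondence principle, semiclassical analysis, rotational dynamics

\section{Introduction}

Many of the quantum systems that one wishes to control are quantizations of mechanical systems. The controllability of a mechanical system can be read from finitely many Lie brackets, whereas that of a Schr\"odinger equation is an infinite-dimensional problem. In this paper we determine what the first property implies for the second when the configuration space is compact.

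Let $M$ be a closed connected Riemannian manifold of dimension $d\geq1$, let $W_1,\dots,W_m$ be smooth real functions on $M$, and let $V\in L^\infty(M,\R)$. We consider the equation
\begin{equation}\label{eq:q}
\ii\frac{\partial\psi}{\partial t}=\Big(-\Delta+V+\sum_{j=1}^m u_j(t)W_j\Big)\psi,\qquad \psi(t)\in L^2(M),
\end{equation}
with piecewise constant controls $u(t)\in\R^m$. Its classical counterpart is the Hamiltonian system on $T^*M$
\begin{equation}\label{eq:c}
\dot z=\vec K(z)+\sum_{j=1}^m u_j(t)\vec W_j(z),\qquad K(q,p)=|p|^2,
\end{equation}
where $\vec F$ is the Hamiltonian vector field of $F$. We omit $V$ in \eqref{eq:c} because a bounded potential has no effect on \eqref{eq:q} in the limit of small times.

System \eqref{eq:c} is \emph{controllable} if any point can be steered to any other. For \eqref{eq:q}, exact controllability in $L^2$ is impossible \cite{BMS}. We call \eqref{eq:q} \emph{approximately controllable} if the reachable set from each unit vector is dense in the unit sphere. We call it \emph{small-time controllable} if, for every $T>0$, its propagators at times at most $T$ are dense in the unitary group $\mathrm U(L^2(M))$ for the strong operator topology. The second property allows one to steer any finite orthonormal family approximately to any other of the same size, as fast as one likes.

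It is known that \eqref{eq:c} may be controllable while \eqref{eq:q} is not. This happens for certain symmetric and asymmetric rotating molecules \cite{BPS,P}, as it does for the harmonic oscillator on the line \cite{MR}. The positive quantum results of \cite{BCS,BPS,P} are proved independently of the classical ones. They use detailed spectral information and require large times. Classical dynamics has been used in the opposite direction, to find obstructions to small-time controllability \cite{BBS}; see also \cite{BCT}.

Positive results in small time are recent. Duca and Nersesyan \cite{DN} introduced a saturation method for controlling the phase of the wave function, which was extended to closed manifolds in \cite{CP}. Beauchard and Pozzoli \cite{BP} deduced small-time approximate controllability on tori and Euclidean spaces. Parada \cite{Par} then treated normal homogeneous spaces, and Buffe, Duca and Parada \cite{BDP} constructed on each closed manifold a suitable family of potentials from a Nash embedding. In this method, a phase $f$ produces the phase $|\nabla f|^2$ with one sign only. On compact manifolds, the works just cited recover the other sign from identities of the form $\sum_j|\nabla f_j|^2=\mathrm{const}$. Potentials that are given in advance need not satisfy such an identity.\\

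There are two evident obstructions to quantum controllability that need not affect \eqref{eq:c}. We say that the system is
\begin{itemize}
\item a \emph{covering} if all the $W_j$ factor through a Riemannian covering $M\to M_0$ of degree at least two;
\item a \emph{product} if $M$ is a Riemannian product $M_1\times M_2$ of manifolds of positive dimension and $W_j(q_1,q_2)=W_j^1(q_1)+W_j^2(q_2)$ for all $j$.
\end{itemize}
Our main result is that there are no others.

\begin{theorem}\label{thm:main}
Let $M$, its metric and $W_1,\dots,W_m$ be real analytic, and assume that the classical system \eqref{eq:c} is controllable. The following properties are equivalent:
\begin{itemize}
\item[(i)] the system is neither a covering nor a product;
\item[(ii)] \eqref{eq:q} is small-time controllable for every $V\in L^\infty(M,\R)$;
\item[(iii)] \eqref{eq:q} is approximately controllable for $V=0$.
\end{itemize}
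\end{theorem}

Classical controllability is an explicit rank condition (Proposition \ref{prop:rank}). It holds, for instance, whenever $(W_1,\dots,W_m)$ is an immersion. It forces $m\geq2$, and we make no claim about systems that are not classically controllable. For smooth data we obtain a sufficient condition of finite order, with no constraint on signs (Theorem \ref{thm:crit}).

A first application concerns a constrained particle in a uniform electric field.

\begin{corollary}\label{cor:sub}
Let $M\subset\R^n$ be a closed connected analytic submanifold with the induced metric, and let $W_j=x_j$, $j=1,\dots,n$. Then \eqref{eq:q} is small-time controllable if and only if $M$ is not the product of two submanifolds of positive dimension lying in orthogonal subspaces. In particular, it is small-time controllable on every closed connected analytic hypersurface.
\end{corollary}

A second application concerns the rotating molecule of \cite{BPS,P}. Here $M={\rm SO}(3)$, $V=0$, $-\Delta=AP_a^2+BP_b^2+CP_c^2$ with rotational constants $A,B,C>0$, and $W_j(R)=\langle R\delta,e_j\rangle$, where $\delta\neq0$ is the dipole. The principal axes are the eigenlines of $J=\mathrm{diag}(A,B,C)$.

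\begin{theorem}\label{thm:top}
For all $A,B,C>0$ the following statements hold.
\begin{itemize}
\item[(i)] With the two fields $e_1,e_2$, the molecule is small-time controllable if $\delta$ is orthogonal to no principal axis. Otherwise it is not approximately controllable.
\item[(ii)] With three fields, the classical system is controllable if and only if the quadratic form $J$ on $\delta^\perp$ is not proportional to the Euclidean one. In that case the molecule is small-time controllable if and only if $\delta$ is not along a principal axis.
\end{itemize}
\end{theorem}

For comparison, \cite{P} obtains controllability with three fields, in large time, for almost every $A>B>C$.\\

Let us describe the proof. Strong and short controls place \eqref{eq:q} in a semiclassical regime. There we first gather almost all of the probability near one point $q_0$. We then contract the wave function to $q_0$ in finite time, in such a way that its rescaled profile converges. At vanishing scale, only the $2$-jets of classical flows matter. We show that all of these jets are reachable, and that they quantize to all unitary operators on profiles. Time reversal brings us back to the original scale.

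The problem of signs is resolved in finite dimension, by means of a theorem of San Martin and Tonelli on semigroups in semisimple Lie groups \cite{SMT}. The idea of using that theorem together with a subgroup of the semigroup comes from \cite{dSSM}. The limit at vanishing scale is a variant of Hepp's \cite{Hepp}, and the universality of quadratic and cubic Hamiltonians on $L^2(\R^d)$ goes back to \cite{LB}.\\

The paper is organized as follows. In Section \ref{sec:c} we prove the classical controllability properties that we need. In Section \ref{sec:q} we quantize them and obtain Theorem \ref{thm:crit}. In Section \ref{sec:s} we show that, for analytic data, its hypotheses fail only for coverings and products, which proves Theorem \ref{thm:main}. Section \ref{sec:t} is devoted to rotating molecules.

\section{Classical controllability}\label{sec:c}

\subsection{Mechanical systems with recurrent drift}

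Set $\Gamma(f,g)=\langle\nabla f,\nabla g\rangle$. Let $\A$ be the smallest real vector space of functions on $M$ that contains $1,W_1,\dots,W_m$ and is stable under $\Gamma$. Let $\mathfrak g$ be the Lie algebra generated by $1,K,W_1,\dots,W_m$ under the Poisson bracket. Since $\{f,\{g,K\}\}=2\Gamma(f,g)$, we have $\A\subset\mathfrak g$. We use three conditions:
\begin{itemize}
\item[(R)] for every $q\in M$, the map $\A\ni f\mapsto df(q)\in T_q^*M$ is onto;
\item[(H1)] for every $q\in M$, each $3$-jet at $q$ is the jet of an element of $\A$;
\item[(H2)] for all $q\neq q'$, the map $\A\ni f\mapsto(df(q),df(q'))\in T_q^*M\times T^*_{q'}M$ is onto.
\end{itemize}
The space $\A$ is the analogue for potentials of the symmetric closure of Lewis and Murray \cite{LM}.

\begin{proposition}\label{prop:rank}
Under {\rm(R)}, the fields $\vec K,\vec W_1,\dots,\vec W_m$ are bracket generating on $T^*M$ and \eqref{eq:c} is controllable. For analytic data, controllability of \eqref{eq:c} implies {\rm(R)}.
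\end{proposition}

\begin{proof}
Under (R), the fields $\vec f$ with $f\in\A$ span the vertical spaces, and the Hamiltonian fields of the functions $\{K,f\}$ project onto $\pm2\nabla f$. This gives bracket generation. The geodesic flow is recurrent, so \eqref{eq:c} is controllable \cite[Section 4.6]{J}.

Conversely, a controllable analytic system is bracket generating \cite[Chapter 5]{AS}. The algebra $\mathfrak g$ is spanned by functions that are homogeneous polynomials in $p$. At $(q,0)$, those of positive degree have Hamiltonian fields tangent to the zero section. It therefore suffices to show that the elements of degree zero belong to $\A$.

Call $F$, homogeneous of degree $k$, admissible if $\mathrm{ad}_{f_1}\cdots\mathrm{ad}_{f_k}F\in\A$ for all $f_1,\dots,f_k\in\A$. The generators of $\mathfrak g$ are admissible. Let $F,G$ be admissible of degrees $k,l$, and apply $k+l-1$ operators $\mathrm{ad}_{f_i}$ to $\{F,G\}$ by Leibniz' rule. In each nonzero term, either $F$ receives $k$ of them and $G$ receives $l-1$, or $F$ receives $k-1$ and $G$ receives $l$. Each such term lies in $\A$. Hence $\{F,G\}$ is admissible, and the claim follows.
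\end{proof}

We call the maps $e^{s\vec W_j}:(q,p)\mapsto(q,p-s\,dW_j(q))$, $s\in\R$, \emph{kicks}. Let $\mathcal S$ be the semigroup generated by the kicks and the maps $e^{t\vec K}$, $t\geq0$. If $\rho(q,p)=(q,-p)$, each generator satisfies $\rho\,\Phi^{-1}\rho=\Phi$. Therefore
\begin{equation}\label{eq:rev}
\Phi\in\mathcal S\ \Longrightarrow\ \rho\,\Phi^{-1}\rho\in\mathcal S .
\end{equation}

\begin{lemma}\label{lem:dense}
Under {\rm(R)}, $\mathcal S$ acts transitively on $T^*M$. Under {\rm(H2)}, the $\mathcal S$-orbit of a pair of points lying over distinct points of $M$ is dense in $T^*M\times T^*M$.
\end{lemma}

\begin{proof}
Let $\Omega$ be $T^*M$ in the first case, and the set of pairs over distinct points in the second. It is open, connected and of full Liouville measure. By the argument of Proposition \ref{prop:rank}, our vector fields are bracket generating on $\Omega$.

Let $O$ be the interior of the $\mathcal S$-orbit of a point of $\Omega$. It is nonempty by Krener's theorem \cite[Chapter 8]{AS}, and $\Phi(O)\subset O$ for all $\Phi\in\mathcal S$. The geodesic flow preserves the measure and the compact sublevel sets of the kinetic energy, so $e^{t\vec K}(O)=O$ up to a null set. Thus the distribution $1_O$ is annihilated by $\vec K$, by the $\vec W_j$ and by all their brackets. It is then constant on $\Omega$, so $O$ is dense.

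In the first case, the set of points that can be steered to a given point also has nonempty interior. It meets $O$, which gives transitivity.
\end{proof}

\subsection{Controllability of $2$-jets}

In the rest of this section and in Section \ref{sec:q} we assume (H1) and (H2).

Fix a maximum point $q_0$ of $\sum_jW_j^2$ and put $z_0=(q_0,0)$. Choose coordinates $x$ centred at $q_0$, orthonormal at $q_0$, in which the Riemannian volume is $dx$. Let $z=(x,\xi)$ be the associated symplectic coordinates.

The function $f_0=-\sum_jW_j(q_0)W_j$ has a critical point at $q_0$, and its Hessian $Q$ satisfies $Q\geq\sum_j dW_j(q_0)^2$. The $dW_j(q_0)$ cannot all vanish, since otherwise $q_0$ would be critical for every element of $\A$. Hence $Q\geq0$ and $Q\neq0$. The kicks by multiples of $f_0$ belong to $\mathcal S$, fix $z_0$, and have linear parts
\begin{equation}\label{eq:kick}
\kappa_s(x,\xi)=(x,\xi+sQx),\qquad s\in\R .
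\end{equation}

Call $g\in\Sp(2d,\R)$ \emph{regular} if its eigenvalues are positive and distinct. The following is the theorem of \cite{SMT}, as recalled in \cite[Lemma 2.3 to Corollary 2.5]{dSSM}, written for the symplectic group.

\begin{theorem}[\cite{SMT}]\label{thm:smt}
Let $S\neq\Sp(2d,\R)$ be a subsemigroup of $\Sp(2d,\R)$ with nonempty interior. Then $\mathrm{int}\,S$ contains regular elements. Moreover, there exist $k\in\{1,\dots,d\}$ and a nonempty compact $S$-invariant set $\mathcal C$ of isotropic $k$-planes with the following property. For each regular $g\in\mathrm{int}\,S$, every $c\in\mathcal C$ is transverse to the sum of the eigenspaces of the $2d-k$ smallest eigenvalues of $g$.
\end{theorem}

\begin{theorem}\label{thm:jets}
Every $2$-jet at $z_0$ of a local symplectomorphism fixing $z_0$ is the $2$-jet of an element of $\mathcal S$.
\end{theorem}

\begin{proof}
These jets form a connected Lie group $G_2$, the semidirect product of $\Sp(2d,\R)$ with the space of cubic forms. Let $S_2\subset G_2$ be the semigroup of jets of the elements of $\mathcal S$ that fix $z_0$, and let $S$ be its image in $\Sp(2d,\R)$.

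\emph{Step 1: $S_2$ has nonempty interior.} Let $\mathfrak p_k$ be the space of Taylor terms of degree $k$ of the elements of $\mathfrak g$ that are $O(|z|^k)$. Then $\{\mathfrak p_2,\mathfrak p_k\}\subset\mathfrak p_k$. By (H1), $\mathfrak p_k$ contains all forms of degree $k$ in $x$ for $k\leq3$, and $|\xi|^2\in\mathfrak p_2$. Taking brackets, we find that $\mathfrak p_2$ contains all quadratic forms in $z$. These act irreducibly on the forms of any given degree, so $\mathfrak p_1$ and $\mathfrak p_3$ are full as well.

Hamiltonian fields lift to the principal $G_2$-bundle of $2$-jets of symplectic charts of $T^*M$. The tangent space of this bundle at a point over $z_0$ is the space of $3$-jets of Hamiltonians modulo constants. The lifted fields are thus bracket generating there. By Krener's theorem, the $\mathcal S$-orbit of the jet of our chart contains a nonempty open set $O$. By Lemma \ref{lem:dense}, there is $\Phi\in\mathcal S$ such that the open set $\Phi(O)$ meets the fibre over $z_0$. This proves the claim.

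\emph{Step 2: $S=\Sp(2d,\R)$.} Suppose not, and take $k$ and $\mathcal C$ from Theorem \ref{thm:smt}. For regular $g\in\mathrm{int}\,S$, let $c(g)$ be the sum of the eigenspaces of its $k$ largest eigenvalues. Then $c(g)=\lim g^nc$ for $c\in\mathcal C$, so $c(g)\in\mathcal C$. By \eqref{eq:kick}, $\kappa_sc(g)\in\mathcal C$ for all $s\in\R$.

By \eqref{eq:rev}, $\rho g^{-1}\rho$ is also a regular element of $\mathrm{int}\,S$. The sum of the eigenspaces of its $2d-k$ smallest eigenvalues is the symplectic orthogonal of $\rho\,c(g)$. Hence the symplectic pairing between $\kappa_sc(g)$ and $\rho\,c(g)$ is nondegenerate for all $s$.

For an isotropic plane $c$ spanned by the columns of $\binom{X}{\Xi}$, put
\[
\mathsf B=X^T\Xi=\mathsf B^T,\qquad \mathsf D=X^TQX\geq0 .
\]
Up to sign, the pairing between $\kappa_sc$ and $\rho c$ has matrix $2\mathsf B+s\mathsf D$. The condition
\begin{equation}\label{eq:gen}
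\mathrm{tr}\big(\mathrm{adj}(\mathsf B)\,\mathsf D\big)\neq0
\end{equation}
does not depend on the basis of $c$. It holds if $\Xi=X$ has orthonormal columns and $QX\neq0$. By analyticity it holds on a dense subset of the connected manifold of isotropic $k$-planes. Since $c(aga^{-1})=a\,c(g)$, we can choose a regular $g\in\mathrm{int}\,S$ such that $c(g)$ satisfies \eqref{eq:gen}.

For this plane, $2\mathsf B+s\mathsf D$ is invertible for all real $s$. So $\mathsf B$ is invertible, and the symmetric matrix $\mathsf D^{1/2}\mathsf B^{-1}\mathsf D^{1/2}$ has no nonzero eigenvalue. Its trace therefore vanishes, which contradicts \eqref{eq:gen}.

\emph{Step 3.} By Steps 1 and 2, some element of $\mathrm{int}\,S_2$ has linear part $-I$. A jet $z\mapsto-z+b(z,z)$ with $b$ bilinear has square equal to the identity. So the identity is interior to $S_2$, and $S_2=G_2$ by connectedness.
\end{proof}

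We fix from now on an element $\Phi_0\in\mathcal S$ that fixes $z_0$ and has linear part $(x,\xi)\mapsto(x/2,2\xi)$.

\subsection{Concentration of measures}

For $\Phi\in\mathcal S$, let $F_\Phi(q)\in M$ be the base point of $\Phi(q,0)$. Let $\mathcal F$ be the semigroup of continuous maps of $M$ generated by the $F_\Phi$. The next proof is a proximality argument of the kind familiar from topological dynamics.

\begin{proposition}\label{prop:conc}
For every probability measure $\mu$ on $M$,
\[
\inf_{F\in\mathcal F}\int_M\dist(F(q),q_0)^2\,d\mu(q)=0 .
\]
\end{proposition}

\begin{proof}
The map $F_0=F_{\Phi_0}$ fixes $q_0$ and has differential $I/2$ there. Choose an open ball $\mathcal B$ around $q_0$ on which $F_0^n\to q_0$ uniformly.

By Lemma \ref{lem:dense}, for each $q$ some element of $\mathcal F$ sends both $q$ and $q_0$ into $\mathcal B$. By compactness, there are an open cover $O_1,\dots,O_N$ of $M$, a neighbourhood $\mathcal B'$ of $q_0$, and $F_1,\dots,F_N\in\mathcal F$ such that $F_i(O_i\cup\mathcal B')\subset\mathcal B$ for all $i$. Take $n$ with $F_0^n(\mathcal B)\subset\mathcal B'$, and put $\mu'=(F_0^n)_*\mu$. Some $i$ satisfies $\mu'(O_i\setminus\mathcal B')\geq\mu'(M\setminus\mathcal B')/N$, and then
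\[
(F_i)_*\mu'(M\setminus\mathcal B)\leq\Big(1-\frac1N\Big)\mu'(M\setminus\mathcal B')\leq\Big(1-\frac1N\Big)\mu(M\setminus\mathcal B).
\]
Iterating, we make the mass outside $\mathcal B$ arbitrarily small. A final large power of $F_0$ concludes the proof.
\end{proof}

\section{Quantum controllability}\label{sec:q}

\subsection{The Schr\"odinger equation at high frequency}

Let $\mathcal K_T$ be the set of finite products of constants of modulus one, operators $e^{-\ii sW_j}$ with $s\in\R$, and operators $e^{\ii t\Delta}$ with $t\geq0$, in which the times $t$ add up to at most $T$. Define the transpose of $U$ by $U^{\mathsf T}\psi=\overline{U^*\overline\psi}$. Each of the factors above equals its transpose, so $\mathcal K_T$ is stable under transposition.

Write $\Phi\in\mathcal S$ as a word in the generators. Replacing $e^{s\vec W_j}$ by $e^{-\ii sW_j/h}$ and $e^{t\vec K}$ by $e^{\ii th\Delta}$, we obtain an operator
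\[
U_h(\Phi)\in\mathcal K_{T_\Phi h},\qquad 0<h\leq1,
\]
where $T_\Phi$ does not depend on $h$.

Let $\Op_h$ be a semiclassical quantization on $M$. We use the following standard facts for fixed $a,b\in C_c^\infty(T^*M)$ and $\psi\in L^2(M)$, with remainders in operator norm; see \cite[Chapters 4, 11, 14, 15]{Z}:
\begin{gather}
\Op_h(a)\Op_h(b)=\Op_h(ab)+O(h),\qquad\|\Op_h(a)\|\leq\sup|a|+O(h^{1/2}),\label{eq:calc}\\
\Op_h(a)\psi\to a(\cdot,0)\psi\quad\text{as }h\to0,\label{eq:zero}\\
\Op_h(a)U_h(\Phi)=U_h(\Phi)\Op_h(a\circ\Phi)+O(h).\label{eq:eg}
\end{gather}
The last one is Egorov's theorem, applied to each factor. The product formula also holds when one of the two operators is multiplication by a smooth function on $M$.

Take $\chi\in C_c^\infty(T^*M)$ equal to $1$ on the image of the zero section under $\Phi$. Then \eqref{eq:zero} and \eqref{eq:eg} give $U_h(\Phi)\psi=\Op_h(\chi)U_h(\Phi)\psi+o(1)$. Applying them again to $a\chi$, with $a\in C^\infty(M)$, we obtain
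\begin{equation}\label{eq:push}
\int_Ma\,|U_h(\Phi)\psi|^2\longrightarrow\int_M(a\circ F_\Phi)\,|\psi|^2\qquad\text{as }h\to0 .
\end{equation}
By density, \eqref{eq:push} holds for all continuous $a$.

Fix a cutoff $0\leq\vartheta\leq1$ supported in our chart and equal to $1$ on an open neighbourhood $\mathcal U$ of $q_0$. For $a$ supported in $T^*\mathcal U$ we have $\Op_h(a)=\vartheta\,a^w(x,hD)\,\vartheta+O(h)$, where $a^w$ is the Weyl quantization on $\R^d$. Define
\[
I_r:L^2(\R^d)\to L^2(M),\qquad(I_r\phi)(x)=\vartheta(x)\,r^{-d/2}\phi(x/r).
\]
These operators are contractions, commute with complex conjugation, and satisfy $I_r^*I_r\to I$ strongly as $r\to0$.

\begin{lemma}\label{lem:comp}
Let $\chi\in C_c^\infty(T^*\mathcal U)$, $r_n\to0$ and $0<h_n\leq r_n^2$. Let $(\psi_n)$ be bounded in $L^2(M)$. Assume that $\psi_n=\Op_{h_n}(\chi)\psi_n+o(1)$ and that, for $i=1,\dots,d$,
\[
\|\Op_{h_n}(x_i\chi)\psi_n\|=O(r_n),\qquad\|\Op_{h_n}(\xi_i\chi)\psi_n\|=O(h_n/r_n).
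\]
Then, along a subsequence, $\psi_n=I_{r_n}\phi+o(1)$ for some $\phi\in L^2(\R^d)$.
\end{lemma}

\begin{proof}
Put $\tilde\psi_n=\chi^w(x,h_nD)\vartheta\psi_n\in L^2(\R^d)$, so that $\psi_n=\vartheta\tilde\psi_n+o(1)$. The Weyl calculus gives
\[
x_i\tilde\psi_n=\Op_{h_n}(x_i\chi)\psi_n+O(h_n),\qquad h_nD_i\tilde\psi_n=\Op_{h_n}(\xi_i\chi)\psi_n+O(h_n).
\]
Thus $\phi_n(y)=r_n^{d/2}\tilde\psi_n(r_ny)$ is bounded in $H^1(\R^d)$ and $|y|\phi_n$ is bounded in $L^2(\R^d)$. By Rellich's theorem, $(\phi_n)$ is relatively compact in $L^2(\R^d)$.
\end{proof}

\subsection{Controllability at vanishing scale}

Let $\mathcal G$ be the set of $G\in\mathrm U(L^2(\R^d))$ with the following property. Given $\varepsilon>0$ and $\phi_1,\dots,\phi_N\in L^2(\R^d)$, for every sufficiently small $r$ there is $U\in\mathcal K_\varepsilon$ such that
\[
\|UI_r\phi_k-I_rG\phi_k\|<\varepsilon,\qquad k=1,\dots,N .
\]
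This set is a strongly closed semigroup, and it contains the constants of modulus one.

\begin{lemma}\label{lem:quant}
The semigroup $\mathcal G$ contains the metaplectic operators, and the operators $e^{\ii P}$ for all real cubic forms $P$ on $\R^d$.
\end{lemma}

\begin{proof}
Let $G$ be one of these operators and write $\hat z=(y,D_y)$. Then $G$ preserves the Schwartz space and $G^*\hat z_iG=(\Phi^\circ_i)^w$ for a polynomial symplectic map $\Phi^\circ$. In the metaplectic case $\Phi^\circ$ is linear, and we set $j=2$. In the cubic case $\Phi^\circ(x,\xi)=(x,\xi+\nabla P(x))$, and we set $j=3$. By Theorem \ref{thm:jets}, there is $\Phi\in\mathcal S$ with $\Phi=\Phi^\circ+O(|z|^3)$ near $z_0$.

Put $h=r^j$, $U_h=U_h(\Phi)$ and $\Lambda_r(y,\eta)=(ry,r^{j-1}\eta)$. Let $w_i\in\{r,r^{j-1}\}$ be the factor by which $\Lambda_r$ multiplies the $i$-th coordinate. In both cases $\Phi^\circ_i\circ\Lambda_r=w_i\Phi_i^\circ$.

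Suppose that $a\in C_c^\infty(T^*\mathcal U)$ satisfies $a=a_0+O(|z|^j)$, where $a_0$ is a polynomial of degree less than $j$. The symbols $r^{-j}(a-a_0)\circ\Lambda_r$ and each of their derivatives are $O((1+|z|)^j)$, uniformly in $r\leq1$. So, for a Schwartz function $\phi$,
\begin{equation}\label{eq:taylor}
\Op_h(a)I_r\phi=I_r(a_0\circ\Lambda_r)^w\phi+O(r^j).
\end{equation}
Choose a real cutoff $\chi$, equal to $1$ near $z_0$, such that $\chi$ and $\chi\circ\Phi$ are supported in $T^*\mathcal U$. Since $r^j/w_i\leq r$, formulas \eqref{eq:eg} and \eqref{eq:taylor} give
\begin{align}
\Op_h(\chi)U_hI_r\phi&=U_hI_r\phi+O(r^j),\notag\\
w_i^{-1}\Op_h(z_i\chi)U_hI_r\phi&=U_hI_r(\Phi_i^\circ)^w\phi+O(r).\label{eq:heis}
\end{align}
Thus Lemma \ref{lem:comp} applies to $U_hI_r\phi$. By a diagonal argument, every sequence $r\to0$ has a subsequence along which
\[
U_hI_r\phi=I_rY\phi+o(1)\qquad\text{for all }\phi\in L^2(\R^d),
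\]
where $Y$ is a linear isometry.

Pair \eqref{eq:heis} with $I_r\phi'$, where $\phi'$ is a Schwartz function, and use \eqref{eq:taylor} for $a=z_i\chi$. In the limit we get $\langle Y\phi,\hat z_i\phi'\rangle=\langle Y(\Phi_i^\circ)^w\phi,\phi'\rangle$. Hence $YG^*$ commutes with every $\hat z_i$ on Schwartz functions. It therefore maps the Gaussian to an element of the kernel of the annihilation operators, that is, to a multiple of itself. Applying the creation operators, we see that $YG^*$ is a scalar, necessarily of modulus one.

The sequence $r\to0$ was arbitrary and $U_h\in\mathcal K_{T_\Phi r^j}$, so $G\in\mathcal G$.
\end{proof}

\begin{proposition}\label{prop:prof}
We have $\mathcal G=\mathrm U(L^2(\R^d))$.
\end{proposition}

\begin{proof}
The operators of Lemma \ref{lem:quant}, together with the constants, form a set stable under inversion. They therefore generate a closed \emph{group} $\mathcal G_0\subset\mathcal G$.

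Let $\mathcal P$ be the vector space of real polynomials $P$ such that $e^{\ii sP}\in\mathcal G_0$ for all $s\in\R$. It contains the quadratic and cubic forms. For $P\in\mathcal P$ we use the limit underlying the saturation method of \cite{DN}:
\[
e^{-\ii P/\sqrt\tau}e^{\ii s\tau\Delta}e^{\ii P/\sqrt\tau}=e^{-\ii s(\sqrt\tau D+\nabla P)^2}\longrightarrow e^{-\ii s|\nabla P|^2}\qquad\text{as }\tau\to0^+ .
\]
The convergence is strong, because the generators converge on $C_c^\infty(\R^d)$, which is a core for the limit. By polarization, $\mathcal P$ is stable under $(P,P')\mapsto\nabla P\cdot\nabla P'$. Taking $P=\ell^3$ and $P'=\ell^n$ with $\ell$ linear, we see by induction that $\mathcal P$ contains all forms of degree at least two. Every real measurable function is an almost everywhere limit of sums of such forms. So $\mathcal G_0$ contains all unitary multiplication operators, and also their conjugates by the Fourier transform.

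The bounded skew-adjoint generators of one-parameter subgroups of $\mathcal G_0$ form a norm closed Lie algebra $\mathfrak u$, by the Trotter and commutator formulas. The complexification $\mathfrak u+\ii\mathfrak u$ contains all indicator functions, and it contains $e^\Delta$. Let $Q_1,Q_2$ be disjoint cubes. The operator $\mathrm{ad}(1_{Q_1}-1_{Q_2})$ is diagonalizable with eigenvalues in $\{0,\pm1,\pm2\}$, and the component of $e^\Delta$ for the eigenvalue $2$ is $1_{Q_1}e^\Delta1_{Q_2}$. This operator thus belongs to $\mathfrak u+\ii\mathfrak u$.

The heat kernel vanishes nowhere and the diagonal of $\R^d\times\R^d$ is a null set, so these operators span a dense subspace of the Hilbert--Schmidt class. Hence $\mathfrak u$ contains all skew-adjoint operators of finite rank. Their exponentials are strongly dense in the unitary group.
\end{proof}

\subsection{Contraction to a point in finite time}

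\begin{proposition}\label{prop:coll}
There is $C>0$ with the following property. For every finite set $\mathcal V$ of unit vectors of $L^2(M)$ and every $\varepsilon>0$, there exist $Z_n\in\mathcal K_\varepsilon$, $r_n\to0$ and profiles $\phi_\psi\in L^2(\R^d)$ such that
\[
\limsup_{n\to\infty}\|Z_n\psi-I_{r_n}\phi_\psi\|\leq C\,\|\dist(\cdot,q_0)\,\psi\|+\varepsilon,\qquad\psi\in\mathcal V .
\]
\end{proposition}

\begin{proof}
We repeat $\Phi_0$ while dividing the semiclassical parameter by $4$ at each step. Let $\Psi$ be $\Phi_0$ followed by the dilation $(q,p)\mapsto(q,p/4)$. Then $\Psi(z)=z/2+O(|z|^2)$ near $z_0$. For $a\in C_c^\infty(T^*\mathcal U)$, formula \eqref{eq:eg} becomes
\begin{equation}\label{eq:eg4}
\Op_{h/4}(a)U_h(\Phi_0)=U_h(\Phi_0)\Op_h(a\circ\Psi)+O(h).
\end{equation}

A smooth contraction without resonances is smoothly linearizable \cite{St}. So there are coordinates $b=(b_1,\dots,b_{2d})$, on a ball $\{|b|<3\varepsilon_0\}\subset T^*\mathcal U$ centred at $z_0$, such that $b\circ\Psi=b/2$. Choose cutoffs $\chi,\chi_1$ with values in $[0,1]$ as follows: $\chi=1$ near $z_0$ and $\mathrm{supp}\,\chi\subset\{|b|<\varepsilon_0\}$, while $\chi_1=1$ on $\{|b|\leq\varepsilon_0\}$ and $\mathrm{supp}\,\chi_1\subset\{|b|<2\varepsilon_0\}$. With $\beta_i=\chi_1b_i$ we have
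\begin{equation}\label{eq:beta}
(\beta_i\circ\Psi)\chi=\tfrac12\chi\beta_i,\qquad(\chi_1\circ\Psi)\chi=\chi .
\end{equation}
By Hadamard's lemma, $(1-\chi)\chi_1$ and the functions $z_i\chi$ are combinations of the $\beta_l$ with coefficients in $C_c^\infty(T^*\mathcal U)$.

Let $0<h\leq1$, $h_n=4^{-n}h$ and $Z_n=U_{h_{n-1}}(\Phi_0)\cdots U_{h_0}(\Phi_0)$. Then $Z_n\in\mathcal K_{2T_{\Phi_0}h}$ for all $n$. For a unit vector $\psi$, define $\psi_0=\psi$ and
\begin{gather*}
\psi_{n+1}=U_{h_n}(\Phi_0)\Op_{h_n}(\chi)\psi_n,\\
N_n=\sum_i\|\Op_{h_n}(\beta_i)\psi_n\|,\qquad\ell_n=\|(1-\Op_{h_n}(\chi))\psi_n\| .
\end{gather*}
The constants below do not depend on $n$, $h$ or $\psi$. By \eqref{eq:calc}, $\|\psi_n\|\leq\prod_k(1+Ch_k^{1/2})\leq C$. By \eqref{eq:eg4} and \eqref{eq:beta},
\[
N_{n+1}\leq\tfrac12(1+Ch_n^{1/2})N_n+Ch_n,\qquad\Op_{h_{n+1}}(\chi_1)\psi_{n+1}=\psi_{n+1}+O(h_n).
\]
The first relation gives $N_n\leq C2^{-n}(N_0+h)$. The second, together with the expression of $(1-\chi)\chi_1$ in terms of the $\beta_l$, gives $\ell_n\leq C(N_n+h_n)$ for $n\geq1$. Therefore
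\[
\|Z_n\psi-\psi_n\|\leq\sum_{k<n}\ell_k\leq\ell_0+C(N_0+h).
\]
The functions $1-\chi(\cdot,0)$ and $\beta_i(\cdot,0)$ are smooth and vanish at $q_0$. By \eqref{eq:zero}, the right-hand side is at most $C\|\dist(\cdot,q_0)\psi\|+\varepsilon$ for all $\psi\in\mathcal V$, provided $h$ is small. Fix such an $h$, with $2T_{\Phi_0}h\leq\varepsilon$.

Now put $r_n=h_n^{1/2}=2^{-n}h^{1/2}$. Since $h$ is fixed, we have $\ell_n\to0$ and
\[
\|\Op_{h_n}(z_i\chi)\psi_n\|\leq C(N_n+h_n)=O(r_n).
\]
Lemma \ref{lem:comp} provides a subsequence, common to all $\psi\in\mathcal V$, along which $\psi_n=I_{r_n}\phi_\psi+o(1)$.
\end{proof}

\subsection{A small-time controllability criterion}

\begin{theorem}\label{thm:crit}
Let the metric and the $W_j$ be smooth, and assume {\rm(H1)} and {\rm(H2)}. Then \eqref{eq:q} is small-time controllable for every $V\in L^\infty(M,\R)$.
\end{theorem}

\begin{proof}
We first show that $\mathcal K_T$ is dense in $\mathrm U(L^2(M))$ for every $T>0$. Let $G$ be unitary, let $\psi^1,\dots,\psi^N$ be orthonormal, and let $\varepsilon>0$. Let $\mathcal V$ consist of the $\psi^k$ and the $\overline{G\psi^k}$.

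Apply Proposition \ref{prop:conc} to the average of the measures $|\psi|^2$, $\psi\in\mathcal V$. It gives $F=F_{\Phi_l}\circ\dots\circ F_{\Phi_1}$ such that $\int\dist(F(\cdot),q_0)^2|\psi|^2<\varepsilon^2$ for all $\psi\in\mathcal V$. Consider $U=U_{h_l}(\Phi_l)\cdots U_{h_1}(\Phi_1)$. Let $h_l\to0$ first, then $h_{l-1}\to0$, and so on, using \eqref{eq:push} each time. We find parameters for which $U\in\mathcal K_\varepsilon$ and $\|\dist(\cdot,q_0)U\psi\|<\varepsilon$ for all $\psi\in\mathcal V$.

Apply Proposition \ref{prop:coll} to $U\mathcal V$, and put $Y_n=Z_nU\in\mathcal K_{2\varepsilon}$. For large $n$,
\[
Y_n\psi^k=I_{r_n}\phi^k+O(\varepsilon),\qquad Y_n\overline{G\psi^k}=I_{r_n}\tilde\phi^k+O(\varepsilon).
\]
Here and below the implied constants depend only on the system and on $N$. The Gram matrices of $(\phi^k)$ and $(\tilde\phi^k)$ are $I+O(\varepsilon)$. So some unitary operator on $L^2(\R^d)$ sends each $\phi^k$ to $\overline{\tilde\phi^k}+O(\varepsilon)$. By Proposition \ref{prop:prof}, for large $n$ there is $U'\in\mathcal K_\varepsilon$ with $U'I_{r_n}\phi^k=\overline{I_{r_n}\tilde\phi^k}+O(\varepsilon)$. Then $Y_n^{\mathsf T}U'Y_n\in\mathcal K_{5\varepsilon}$, and
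\[
Y_n^{\mathsf T}U'Y_n\psi^k=\overline{Y_n^*I_{r_n}\tilde\phi^k}+O(\varepsilon)=G\psi^k+O(\varepsilon).
\]
This proves the density of $\mathcal K_T$.

Let $\mathcal R$ be the closed semigroup of unitary operators that are strong limits of propagators of \eqref{eq:q} at times tending to zero. By Duhamel's formula, removing $V$ changes a propagator at time $t$ by at most $t\|V\|_\infty$ in norm. So $\mathcal R$ does not depend on $V$, and we may take $V=0$. We have $e^{-\ii sW_j}=\lim_{\tau\to0}e^{-\ii\tau(-\Delta+sW_j/\tau)}$ strongly. Hence, by the first part and the compactness of the circle, each unitary $G$ has a multiple $\zeta G\in\mathcal R$ with $|\zeta|=1$.

It remains to remove the constant. The scalars in $\mathcal R$ form a closed subsemigroup of the circle, hence a group. If $G\in\mathcal R$ and $\zeta G^{-1}\in\mathcal R$, then $\zeta I\in\mathcal R$, so $G^{-1}\in\mathcal R$. Thus $\mathcal R$ is a group, and it contains all commutators of unitary operators. In particular it contains $\mathrm{SU}(E)\oplus I$ for every finite-dimensional subspace $E$. These subgroups have dense union in $\mathrm U(L^2(M))$.
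\end{proof}

\begin{remark}\label{rem:bounded}
Small-time controllability implies that the propagators are dense, in large time, even when $u$ is confined to a neighbourhood of the origin. Indeed, their closure is a group by recurrence, and Trotter's formula restores all values of $u$; see \cite{Keyl}.
\end{remark}

\section{Coverings and products}\label{sec:s}

\subsection{Noncontrollable configurations}

\begin{proposition}\label{prop:obs}
If the system is a covering or a product, then \eqref{eq:q} with $V=0$ is not approximately controllable.
\end{proposition}

\begin{proof}
For a covering, the functions pulled back from $M_0$ form a nonzero proper closed invariant subspace. For a product, the unit vectors $\psi_1\otimes\psi_2$ form a proper closed invariant subset of the unit sphere.
\end{proof}

\subsection{The structure of $\A$ for analytic data}

In this subsection the data are analytic. Let $\mathcal D$ be the group generated by the flows of the fields $\nabla f$, $f\in\A$, and let $\overline\A$ be the closure of $\A$ in $C^\infty(M)$. We first note that
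\begin{equation}\label{eq:inv}
g\circ\varphi\in\overline\A\qquad\text{for all }g\in\overline\A,\ \varphi\in\mathcal D .
\end{equation}
Indeed, let $f,g\in\A$ and let $\Lambda$ be a distribution that annihilates $\A$. The function $t\mapsto\langle\Lambda,g\circ e^{t\nabla f}\rangle$ is analytic, and all its derivatives vanish at $t=0$. The Hahn--Banach theorem gives \eqref{eq:inv}. In particular, $\mathcal D$ transports the spaces of finite jets of $\A$ at any finite set of points.

We now assume (R). Then $\mathcal D$ is transitive. More precisely, if $f_1,\dots,f_d\in\A$ have independent differentials at $q$ and
\[
\varphi_t=e^{t_1\nabla f_1}\circ\dots\circ e^{t_d\nabla f_d},
\]
then $t\mapsto\varphi_t(q)$ is a local parametrization of $M$. Moreover $\A$ contains a Morse function, by parametric transversality applied to a finite-dimensional subspace that satisfies (R).

\begin{lemma}\label{lem:cov}
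Write $q\sim q'$ if $f(q)=f(q')$ for all $f\in\A$. All classes have the same finite cardinality, and $M\to M/{\sim}$ is a Riemannian covering. In particular, if the system is not a covering, then $\A$ separates points.
\end{lemma}

\begin{proof}
The classes are closed, and they are discrete by (R), so they are finite. By \eqref{eq:inv} they are permuted by $\mathcal D$, so they have the same cardinality $\nu$.

Let $q\sim q'$, and take $f_i$ and $\varphi_t$ as above. The Gram matrix $(\Gamma(f_i,f_j))$ is the same at $q$ and $q'$, so the $df_i$ are also independent at $q'$. Hence $\tau:\varphi_t(q)\mapsto\varphi_t(q')$ is a local analytic diffeomorphism, and $f\circ\tau=f$ for all $f\in\A$. It preserves the coordinates $f_i$ and the coefficients $\Gamma(f_i,f_j)$ of the cometric, so it is an isometry. The class of each point near $q$ consists of its images under these $\nu$ maps. The statement follows.
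\end{proof}

\begin{lemma}\label{lem:prod}
Assume that $\A$ separates points. Then either the system is a product, or $\A$ realizes all jets of all orders at every point.
\end{lemma}

\begin{proof}
\emph{Step 1: leading terms.} Let $\sigma_k(q)\subset S^kT_q^*M$ be the space of Taylor terms of degree $k$ of the elements of $\A$ that vanish to order at least $k$ at $q$. The sum $\sigma=\bigoplus_k\sigma_k$ is stable under $\Gamma_0(P,P')=\nabla P\cdot\nabla P'$, computed with the Euclidean metric of $T_qM$. Since $\sigma_1=T_q^*M$, it is stable under differentiation. Its annihilator, among differential operators with constant coefficients, is thus a homogeneous ideal. The complex zero set of this ideal is
\[
X_q=\{\xi\in T_q^*M\otimes\mathbb C\mid\xi^k\in\sigma_k\otimes\mathbb C\text{ for all }k\}.
\]

We claim that $X_q\neq\{0\}$; this is the classical test for infinite type \cite{GQS}. Otherwise the Nullstellensatz gives $\sigma_k=0$ for large $k$. By analyticity $\A$ is then finite-dimensional, so $\A=\overline\A$. Let $q_1$ be a minimum point of a Morse function $f\in\A$, and take $g\in\A$ with $dg(q_1)\neq0$. The functions $g\circ e^{t\nabla f}\in\A$ are uniformly bounded, but their differentials at $q_1$ are unbounded as $t\to+\infty$. This is impossible in a finite-dimensional space.

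We have $\Gamma_0(\xi^{a+1},\eta^{b+1})=(a+1)(b+1)(\xi\cdot\eta)\,\xi^a\eta^b$, where the dot product is complex bilinear. Hence
\begin{equation}\label{eq:span}
\xi,\eta\in X_q,\quad\xi\cdot\eta\neq0\quad\Longrightarrow\quad\mathrm{span}_{\mathbb C}\{\xi,\eta\}\subset X_q .
\end{equation}
Taking $\eta=\overline\xi$, we see that $X_q$ contains a nonzero real covector. Let $E$ be a maximal real subspace contained in $X_q$, and let $\eta\in X_q$ be real and not orthogonal to $E$. By \eqref{eq:span} and the closedness of $X_q$, we get $E+\R\eta\subset X_q$, so $\eta\in E$. It follows that the maximal real subspaces $E_1,\dots,E_n$ contained in $X_q$ are pairwise orthogonal. By polarization, $S^kE_i\subset\sigma_k$ for all $k$.

If $E_1=T_q^*M$, then $\A$ realizes all jets at $q$, and hence at every point by \eqref{eq:inv}. From now on we assume the contrary. With $E_0=(E_1\oplus\dots\oplus E_n)^\perp$, the decomposition
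\begin{equation}\label{eq:split}
T_q^*M=E_0\oplus E_1\oplus\dots\oplus E_n
\end{equation}
has at least two nonzero terms.

\emph{Step 2: the decomposition is parallel.} The spaces $E_1,\dots,E_n$ are defined by $\sigma$ without reference to the metric, so $\mathcal D$ transports them, up to permutation. We show that it also transports $E_0$.

If $f\in\A$ is critical at $q$, the flow of $\nabla f$ fixes $q$ with differential $e^{t\nabla^2f}$. By continuity in $t$, it preserves each $E_i$, $i\geq1$. Since $\nabla^2f$ is symmetric, it also preserves $E_0$. So every element of $\sigma_2$ is block diagonal with respect to \eqref{eq:split}.

The space $\sigma_2$ contains a positive definite form at a minimum of a Morse function in $\A$, and hence at every point. Subtracting its blocks on $E_1,\dots,E_n$, we obtain an element of $\sigma_2$ with range $E_0$. Transport this element by some $\varphi\in\mathcal D$. The result is block diagonal, and its range is complementary to $E_1\oplus\dots\oplus E_n$. Its range is therefore $E_0$, as required.

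Using the maps $\varphi_t$, we see that the $E_i$ are locally smooth subbundles, invariant under the local flows of all $\nabla f$, $f\in\A$. The corresponding orthogonal projectors $\Pi_i$ thus have zero Lie derivative along $\nabla f$. Identifying vectors with covectors, this reads
\[
\nabla_{\nabla f}\Pi_i=[\nabla^2f,\Pi_i].
\]
The left-hand side is symmetric and the right-hand side is antisymmetric, so both vanish. By (R), the $\Pi_i$ are parallel. Moreover, they commute with the Hessian of every $f\in\A$.

\emph{Step 3: the decomposition is global.} By de Rham's theorem, the universal cover of $M$ is a Riemannian product $\prod_i\widetilde M_i$, indexed by the nonzero terms of \eqref{eq:split}. The lift of $f\in\A$ has vanishing mixed Hessian. It can thus be written as $c+\sum_if^i(x_i)$, where the $f^i$ are bounded and normalized by $\inf f^i=0$.

A deck transformation $\gamma$ permutes the factors: $\gamma(x)_{s(i)}=\gamma_i(x_i)$ for a permutation $s$ and isometries $\gamma_i$. Invariance of $f$ shows that $f^{s(i)}\circ\gamma_i-f^i$ is constant, and the normalization shows that the constant is zero.

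Suppose that $s(i)\neq i$ for some $i$. At a point with $x_{s(i)}=\gamma_i(x_i)$ we then have $|df^{s(i)}|=|df^i|$ for every $f\in\A$, contrary to (R). So $s$ is the identity. The isometry that acts by $\gamma_i$ on the $i$-th factor and trivially on the others then preserves every $f\in\A$. Since $\A$ separates the points of $M$, it is a deck transformation. The deck group is therefore a product of groups acting on the single factors. Hence $M$ is a Riemannian product, on which each $W_j$ is a sum of functions of the factors.
\end{proof}

\begin{lemma}\label{lem:two}
If $\A$ separates points and realizes all jets at every point, then {\rm(H2)} holds.
\end{lemma}

\begin{proof}
Fix $q\neq q'$. The space $\A'=\{f\in\A\mid df(q')=0\}$ has finite codimension in $\A$ and is stable under $\Gamma$. Its spaces $\sigma'_k$ of leading terms at $q$ therefore equal $S^kT_q^*M$ for large $k$. Suppose that some $f\in\A'$ has $df(q)\neq0$. Differentiation along $\nabla f(q)$ maps $\sigma_k'$ into $\sigma'_{k-1}$, and it maps $S^kT_q^*M$ onto $S^{k-1}T_q^*M$. So $\sigma'_1=T_q^*M$, and (H2) holds at $(q,q')$.

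Assume now that (H2) fails at $(q,q')$. Then every $f\in\A'$ is critical at $q$. So there is a linear isomorphism $L$ such that $\nabla g(q)=L\nabla g(q')$ for all $g\in\A$. Applying this identity to $\Gamma(f,g)$ with $f\in\A'$ gives
\[
\nabla^2f(q)=L\,\nabla^2f(q')\,L^{-1}.
\]
The left-hand side is symmetric, and $\nabla^2f(q')$ is an arbitrary symmetric operator. Thus $L^TL$ commutes with all symmetric operators, and $L^TL=\lambda I$ with $\lambda>0$. In other words,
\begin{equation}\label{eq:conf}
\Gamma(f,g)(q)=\lambda\,\Gamma(f,g)(q'),\qquad f,g\in\A .
\end{equation}

By \eqref{eq:inv}, (H2) fails on the whole $\mathcal D$-orbit of $(q,q')$. So \eqref{eq:conf} holds on this orbit, with $\lambda$ depending a priori on the pair. Along a trajectory $(q(t),q'(t))$ of a field $\nabla g$, $g\in\A$, it gives
\[
\frac{d}{dt}F(q(t))=\lambda(t)\frac{d}{dt}F(q'(t)),\qquad F\in\A .
\]
For $F=\Gamma(f,f)$ we also have $F(q(t))=\lambda(t)F(q'(t))$. Comparing the two identities, with $df(q'(t))\neq0$, yields $\dot\lambda=0$. Hence $\lambda$ is constant on the orbit, and so is $F(q)-\lambda F(q')=:c_F$ for each $F\in\A$.

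The orbit projects onto $M$ in both factors, so $F(M)=\lambda F(M)+c_F$. Since $F(M)$ is a compact interval, which is nontrivial for some $F$, this forces $\lambda=1$ and then $c_F=0$ for all $F$. Thus $\A$ does not separate $q$ from $q'$, a contradiction.
\end{proof}

\subsection{Controllability of analytic systems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Condition (R) holds by Proposition \ref{prop:rank}. If (i) holds, Lemmas \ref{lem:cov}, \ref{lem:prod} and \ref{lem:two} give (H1) and (H2), and Theorem \ref{thm:crit} gives (ii). Clearly (ii) implies (iii). Finally, (iii) implies (i) by Proposition \ref{prop:obs}.
\end{proof}

\begin{remark}
The quotient $M/{\sim}$ satisfies {\rm(R)} and the separation of points, and both properties pass to the factors of a product. By induction on the dimension, every controllable analytic system \eqref{eq:c} is a finite covering, possibly trivial, of a product of one or more systems whose Schr\"odinger equations are small-time controllable.
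\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:sub}]
The $W_j$ satisfy (R) and separate points, so the system is classically controllable and is not a covering. It is a product exactly when $M$ is a Riemannian product on which the embedding has the form $w_1(q_1)+w_2(q_2)$. In that case the ranges of $dw_1(q_1)$ and $dw_2(q_2)$ are orthogonal for all $q_1,q_2$, so $w_1$ and $w_2$ take values in orthogonal affine subspaces. Each factor is closed, and hence has positive codimension in its subspace, so $n\geq d+2$. We conclude by Theorem \ref{thm:main}, recalling that small-time controllability does not depend on $V$.
\end{proof}

\section{Controllability of rotating molecules}\label{sec:t}

The rotational Hamiltonian is minus the Laplacian of the left-invariant metric on ${\rm SO}(3)$ whose cometric is $J$. We normalize $|\delta|=1$. Choose a positive orthonormal body frame $(\epsilon_1,\epsilon_2,\delta)$ in which
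\[
J=\begin{pmatrix}n_1&0&\mu_1\\0&n_2&\mu_2\\\mu_1&\mu_2&*\end{pmatrix},\qquad\text{and put}\qquad\mathsf N=\mathrm{diag}(n_2,n_1,0).
\]
The dipole is along a principal axis if and only if $\mu_1=\mu_2=0$. It is orthogonal to no principal axis if and only if $n_1\neq n_2$ and $\mu_1\mu_2\neq0$.

Write $x_j=R^Te_j$, so that $W_j=\delta\cdot x_j$. A body angular velocity $\omega$ gives $\dot x_j=-\omega\times x_j$. Identifying covectors with vectors of the body frame, we obtain
\begin{equation}\label{eq:top}
dW_j=\delta\times x_j,\qquad G_{ij}:=\Gamma(W_i,W_j)=x_i\cdot\mathsf Nx_j,\qquad dG_{ij}=\mathsf Nx_j\times x_i+\mathsf Nx_i\times x_j .
\end{equation}
The system is never a product. Indeed, a three-dimensional product has a circle factor, while $\pi_1({\rm SO}(3))$ is finite.

\begin{proof}[Proof of Theorem \ref{thm:top}]
\emph{Three fields.} If $n_1=n_2$, then $G_{ij}=n_1(\langle e_i,e_j\rangle-W_iW_j)$. All elements of $\A$ are then functions of $R\delta\in S^2$, and (R) fails.

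If $n_1\neq n_2$, then $\A$ contains the components of $R\mapsto(R\delta,R\mathsf NR^T)$. This is an orbit map, whose stabilizer consists of the identity and the half-turn $r_\delta$ about $\delta$. It is therefore an immersion, and (R) holds. By Lemma \ref{lem:cov}, the system is a covering exactly when $R\mapsto Rr_\delta$ is an isometry. This means that $r_\delta$ commutes with $J$, that is, that $\delta$ is along a principal axis. Proposition \ref{prop:rank} and Theorem \ref{thm:main} give (ii).

\emph{Two fields, negative part.} Let $\delta$ be orthogonal to a principal axis $w$. Let $s_w$ and $s_3$ be the reflections across $w^\perp$ and $e_3^\perp$. Then $R\mapsto s_3Rs_w$ is a nontrivial isometric involution that preserves $W_1$ and $W_2$. The functions invariant under it form a nonzero proper closed invariant subspace.

\emph{Two fields, positive part.} Assume $n_1\neq n_2$ and $\mu_1\mu_2\neq0$, and let $\A$ now be generated by $W_1,W_2$. The set $\mathcal O=\{W_1=1\}$ is a circle, on which
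\[
x_1=\delta,\qquad x_2=(\cos\theta,\sin\theta,0),\qquad x_3=(-\sin\theta,\cos\theta,0).
\]
By \eqref{eq:top}, on $\mathcal O$ we have
\[
dW_2=x_3,\qquad dG_{12}=(n_1\sin\theta,-n_2\cos\theta,0),\qquad dG_{22}=(n_2-n_1)\sin2\theta\;\delta .
\]
These covectors are independent when $\sin2\theta\neq0$.

Let $\Sigma$ be the closed set where (R) fails. We have just seen that $\Sigma\cap\mathcal O$ is finite. The set $\Sigma$ is invariant under $\mathcal D$, by \eqref{eq:inv}. It is also invariant under left multiplication by rotations about $e_3$, which are isometries preserving the span of $W_1,W_2$.

Suppose that $\Sigma\neq\emptyset$, and let $R_0$ maximize $W_1$ on $\Sigma$. Invariance under the flow of $\nabla W_1$ gives $dW_1(R_0)=0$, so $W_1(R_0)=\pm1$. The half-turn about $e_3$ changes the sign of $W_1$, so $R_0\in\mathcal O$. Thus $\sin2\theta=0$ at $R_0$, and $x_3=\pm\epsilon_i$ for some $i\in\{1,2\}$.

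At $R_0$, the field $\nabla W_2$ has body velocity $Jx_3=n_ix_3\pm\mu_i\delta$, while the rotation about $e_3$ has body velocity $x_3$. Combining the two flows, we get a smooth curve $R(s)$ in $\Sigma$ with $R(0)=R_0$ and initial velocity $\pm\mu_i\delta\neq0$. This velocity is tangent to $\mathcal O$, so $1-W_1(R(s))=O(s^4)$.

Near $\mathcal O$ we have $|\nabla W_1|^2\geq c(1-W_1)$ with $c>0$. The trajectory of $\nabla W_1$ issued from $R(s)$ therefore has length $O(s^2)$, and it converges to a point of $\Sigma\cap\mathcal O$. The distance from that point to $R_0$ is comparable to $|s|$. This contradicts the finiteness of $\Sigma\cap\mathcal O$. Hence (R) holds.

It remains to exclude a covering. A point equivalent to $\theta\in\mathcal O$ lies in $\mathcal O$ and gives the same value to $G_{22}=n_2\cos^2\theta+n_1\sin^2\theta$. It is thus one of $\theta$, $-\theta$, $\pi+\theta$, $\pi-\theta$. On $\mathcal O$,
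\[
\Gamma(W_2,G_{22})=(n_2-n_1)\sin2\theta\,(\mu_2\cos\theta-\mu_1\sin\theta).
\]
Since $\mu_1\mu_2\neq0$, this function takes four distinct values at those points for all but finitely many $\theta$. So some class is a single point, and by Lemma \ref{lem:cov} all classes are. Hence $\A$ separates points and the system is not a covering. Theorem \ref{thm:main} gives (i).
\end{proof}

\begin{remark}
For $A>B>C$, the equality $n_1=n_2$ means that $\delta_b=0$ and $(B-C)\delta_a^2=(A-B)\delta_c^2$. This is the Hess--Appelrot configuration of the heavy top \cite{DG}, in which the hypersurface $\langle P,\delta\rangle=0$ is invariant whatever the field. These two dipole axes must therefore be excluded from the classical controllability statement \cite[Theorem 3]{P}. With three fields, they are the only dipoles of an asymmetric top for which small-time controllability is not decided here.
\end{remark}

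\end{document}
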